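\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\z}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\vx}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}

\title{Sharp chaos exponents in exactly solvable KPZ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
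Models in the Kardar--Parisi--Zhang (KPZ) class are predicted to be chaotic: a system of size $n$ should forget its fluctuations once a proportion $n^{-1/3}$ of the disorder has been refreshed. We prove this exponent for the corner growth model and the inverse-gamma polymer, and we find the rate of forgetting at every larger noise level. If each weight is resampled with probability $t\in[n^{-1/3},1/2]$, then the covariance of the two passage times (or free energies) is $n^{1/3+o(1)}t^{-1}$, and the expected overlap of the two paths is $n^{1/3+o(1)}t^{-2}$. The proof uses the independence of Busemann increments in crossing directions to bound the probability that a location is nearly optimal on many scales at once. As applications, we determine the lower tail of the Fourier spectrum, and we show that for $t\ge n^{-1/3+o(1)}$ the corner growth model and its perturbation converge to two independent directed landscapes.
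\end{abstract}

\section{Introduction}

A universality class describes the size and the law of fluctuations. It should also describe how they respond to a change in the underlying randomness. For sums of independent variables the answer is simple. If a proportion $t$ of the summands is resampled, the old and the new sum have correlation $1-t$, however many summands there are. Gaussian fluctuations are stable.

For the class introduced by Kardar, Parisi and Zhang \cite{KPZ}, which contains random growth models and directed polymers, the opposite is expected. A scaling argument from the physics literature \cite{Zha,FH,dSB} goes as follows. Resampling a proportion $t$ of the disorder changes the energy of a path of length $\ell$ by a random amount of order $\sqrt{t\ell}$. Competing paths differ in energy by $\ell^{1/3}$. The two quantities balance at $\ell=t^{-3}$. Longer systems should therefore lose all memory of their fluctuations, which places the onset of \emph{chaos} at $t=n^{-1/3}$ for a system of size $n$.

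The exactly solvable models are the natural place to test this prediction. In a single environment they are very well understood, from the Tracy--Widom law \cite{Joh} to the full scaling limit \cite{DOV,DV}. The formulas behind these results do not describe two correlated environments, however. What is known about chaos comes from variance identities and from the geometry of near-optimal paths. It locates the transition for the paths, but not for their energy.

A more flexible set of tools is the \emph{coupling method}, which compares a model with its stationary versions through \emph{Busemann functions}. Shen \cite{Shen} proved that Busemann increments in different directions are independent when the associated geodesics are forced to cross. He used this to bound the probability that a polymer ends near a prescribed point. We use the same independence on many scales, and combine it with ideas from the Fourier analysis of critical percolation \cite{GPS}. This determines the covariance of the energies and the overlap of the paths at all noise levels, up to subpolynomial factors.

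\section{Main results}

We treat one model at zero temperature and one at positive temperature, with a common notation. In both, $X=\{X_\z\}_{\z\in\Z^2}$ is an i.i.d.\ field and $\Pi^{\p,\q}$ is the set of up-right paths from $\p$ to $\q$. The vertex $(i,j)$ has \emph{level} $s=i+j$ and \emph{position} $x=i-j$, and we also write it as $\vx xs$. Left and right refer to positions. For a pair $\p\le\q$, the differences of the levels and of the positions are its \emph{duration} and its \emph{displacement}.

\subsection{The corner growth model}

In the corner growth model (CGM) the weights $X_\z$ are $\mathrm{Exp}(1)$ variables and
\[
G(\p,\q)=\max_{\pi\in\Pi^{\p,\q}}\sum_{\z\in\pi}X_\z .
\]
The almost surely unique maximizer is the \emph{geodesic}. For $\rho\in(0,1)$ put $\xi[\rho]=((1-\rho)^2,\rho^2)$. Almost surely, a unique semi-infinite geodesic with direction $\xi[\rho]$ leaves each vertex; see \cite{Sep18}.

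\subsection{The inverse-gamma polymer}

Here $e^{X_\z}$ has the inverse-gamma distribution \cite{Sep12}. As in \cite{Shen}, we take the shape parameter to be $1$, so that $e^{-X_\z}\sim\mathrm{Exp}(1)$. The partition function and the free energy are
\[
Z(\p,\q)=\sum_{\pi\in\Pi^{\p,\q}}\exp\Big(\sum_{\z\in\pi}X_\z\Big),\qquad G(\p,\q)=\log Z(\p,\q).
\]
The quenched measure $Q_{\p,\q}$ gives each path its share of $Z(\p,\q)$. Directions are indexed by $\xi[\rho]=(\Psi_1(\rho),\Psi_1(1-\rho))$, where $\Psi_1$ is the trigamma function. In both models $\xi[\rho]$ leans to the right when $\rho<1/2$.

\subsection{Busemann function}

Let $\mathbf v_N$ go to infinity in the direction $\xi[\rho]$. The Busemann function is the almost sure limit
\[
B^\rho_{\p,\p'}=\lim_{N\to\infty}\big[G(\p,\mathbf v_N)-G(\p',\mathbf v_N)\big];
\]
see \cite{Sep18,GRSY}. We need the following case of Shen's theorem, whose proof rests on the queueing description of Fan and Sepp\"al\"ainen \cite{FS} and its positive-temperature analogue.

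\begin{theorem}[{\cite[Theorem 2.1]{Shen}}]\label{shen}
Fix a vertex $\vx xs$ and $\rho<\rho'$. In both models, the increments
\[
B^{\rho}_{\vx{y+2}s,\vx ys}\quad(y<x),\qquad B^{\rho'}_{\vx{y+2}s,\vx ys}\quad(y\ge x)
\]
are mutually independent.
\end{theorem}

Each increment of $B^\rho$ is a difference of two independent variables with parameters $\rho$ and $1-\rho$. They are exponential in the CGM and log-inverse-gamma in the polymer. For $\rho\in[\frac14,\frac34]$ the increments therefore have mean $O(|\rho-\frac12|)$, variance bounded below, and uniformly exponential tails.

\subsection{Resampling the environment}

Let $X^t$ be obtained from $X$ by replacing each weight, independently with probability $t$, by a fresh copy. Fix a vertex $\mathbf v$ on level $n$ whose position is at most $n^{2/3}\log n$ in absolute value, for example $\mathbf v=(N,N)$ with $n=2N$. Put $T=G(\mathbf 0,\mathbf v)$. Let $\gamma$ be the geodesic from $\mathbf 0$ to $\mathbf v$, or in the polymer a sample from $Q_{\mathbf 0,\mathbf v}$. Define $T^t$ and $\gamma^t$ in the same way from $X^t$, with the two paths sampled independently given the environments. We study
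\[
\cC(t)=\Cov(T,T^t),\qquad \cO(t)=\E|\gamma\cap\gamma^t| .
\]

For Gaussian weights, Chatterjee \cite{Cha} expressed the variance as an integral of the overlap over the noise level. In a solvable model this principle gives $\cO(t)\le Cn^{2/3}/t$. Ganguly and Hammond \cite{GH} proved, in Brownian last-passage percolation, that the overlap is macroscopic for $t\le n^{-1/3-o(1)}$ and is not for $t\gg n^{-1/3}$. Decorrelation of the energy at the same scale was left as a conjecture. For lattice models with general weights, Ahlberg, Deijfen and Sfragara \cite{ADS} showed that $T$ is stable for $t\ll\Var(T)/n$, and that the overlap is $o(n)$ for $t\gg\Var(T)/n$. Ahlberg, Hillairet and Toropova \cite{AHT} established noise sensitivity, in the sense of \cite{BKS}, for last-passage times. In the continuum, Himwich and Parekh \cite{HP} proved that the directed landscape is a black noise. To our knowledge, neither the threshold exponent for $\cC$ nor the order of $\cC$ and $\cO$ above the threshold was known in any KPZ lattice model.

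\subsection{Main results}

The following theorems hold for both models.

\begin{theorem}\label{main}
There are constants $C_0,n_0$ such that the following holds with
\[
\Lambda_n=\exp\big(C_0(\log\log n)^4\big)=n^{o(1)}.
\]
For all $n\ge n_0$ and $t\in[0,\frac12]$, writing $\theta=\max(t,n^{-1/3})$,
\[
\Lambda_n^{-1}\,\frac{n^{1/3}}{\theta}\le\cC(t)\le\Lambda_n\frac{n^{1/3}}{\theta},
\qquad
\Lambda_n^{-1}\,\frac{n^{1/3}}{\theta^2}\le\cO(t)\le\Lambda_n\frac{n^{1/3}}{\theta^2}.
\]
\end{theorem}

\begin{remark}
Dividing by $\cC(0)=\Var T$ gives
\[
\operatorname{Corr}(T,T^t)=\frac{n^{o(1)}}{tn^{1/3}}\qquad\text{for }n^{-1/3}\le t\le\tfrac12 .
\]
The Poincar\'e inequality gives $\cC(0)-\cC(t)\le Ctn$, so the correlation tends to $1$ when $t\le n^{-1/3}\Lambda_n^{-2}$. The threshold exponent is therefore exactly $1/3$. For fixed $t>0$ the overlap is $n^{1/3+o(1)}$, the same as for two independent environments. The variance identity gives only $O(n^{2/3})$.
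\end{remark}

\begin{remark}
We do not remove the factor $\Lambda_n$. In particular, we do not prove decorrelation when $tn^{1/3}$ diverges arbitrarily slowly. Nor do we construct a limit at $t\asymp n^{-1/3}$, a problem recorded as open in \cite{RVV}.
\end{remark}

Our first application concerns the Hoeffding decomposition $T=\sum_ST_S$. Here $T_S$ depends only on the weights in $S$, and its average over any one of them is zero. The numbers $w(S)=\E T_S^2$ form the \emph{Fourier spectrum} of $T$. The next result is an analogue of the lower tail estimate of Garban, Pete and Schramm \cite{GPS} for percolation crossings. In the two applications, $C_0$ may have to be enlarged.

\begin{theorem}\label{spec}
For $n\ge n_0$ and $1\le k\le n^{1/3}$,
\[
\Lambda_n^{-1}\,k\,n^{1/3}\le\sum_{1\le|S|\le k}w(S)\le\Lambda_n\,k\,n^{1/3}.
\]
\end{theorem}

The second application upgrades decorrelation to independence.

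\begin{theorem}\label{indep}
Fix $k$ and $A$. For each $n$, let $(\p_i,\q_i)_{i\le k}$ be pairs with durations in $[n/A,An]$ and displacements in $[-An^{2/3},An^{2/3}]$. Let $Y$ be the vector with entries $n^{-1/3}(G(\p_i,\q_i)-\E G(\p_i,\q_i))$, and let $Y^t$ be the same vector in the environment $X^t$. If $t=t_n\ge n^{-1/3}\Lambda_n^2$, then $\Cov(\phi(Y),\psi(Y^t))\to0$ for all Lipschitz functions $\phi,\psi$.
\end{theorem}

The rescaled CGM converges to the directed landscape \cite{DV}. For such $t_n$, the CGM and its perturbation therefore converge jointly, in finite-dimensional distributions, to two independent directed landscapes.

The proof of Theorem \ref{main} cuts the levels into slabs of height about $t^{-3}$ and has two parts. Below that scale, the perturbed geodesic stays in a thin set determined by the original environment. This gives the lower bounds, and a differential inequality which shows that the noise destroys the part of the spectrum that meets many slabs. Above that scale, we bound the part of the spectrum that meets few slabs. Both parts rest on one estimate, Proposition \ref{annprob}, which is where Theorem \ref{shen} enters.

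Several ingredients have predecessors. Bounding small spectral sets through empty annuli comes from \cite{GPS}, and differential inequalities in the noise level were used in \cite{TV}. The analysis of a perturbed geodesic as a near-optimal path is central to \cite{GH}. The two-sided random walk comparison follows \cite{BBS,Shen}.

\subsection{Organization of the paper}

Section \ref{prelim} collects the preliminary estimates and Section \ref{proof} proves Theorem \ref{main}. Both are written for the CGM. Section \ref{poly} supplies the changes needed for the polymer and proves Theorems \ref{spec} and \ref{indep}. Three standard inequalities are recorded in the appendix.

\section{Preliminaries}\label{prelim}

Throughout, $n$ is large and $K=\lceil(\log n)^2\rceil$. The constants $C,c>0$ may change from line to line. A quantity is \emph{negligible} if it is $O(n^{-p})$ for every $p$, uniformly in the other parameters, and $o_*$ denotes such a quantity. We write $\gamma_s$ for the position of $\gamma$ on level $s$.

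We begin with the noise operator $P_tf=\E[f(X^t)\mid X]$, which multiplies the Hoeffding component $f_S$ by $(1-t)^{|S|}$. Given $t$, we always put
\[
\tau=1-\sqrt{1-t}\in[t/2,t],
\]
so that $P_t=P_\tau^2$. Let $I_\z=\P(\z\in\gamma\mid X)$. As a function of $X_\z$, the variable $T$ is convex and has derivative $I_\z$. We have
\begin{equation}\label{CO}
\cC(t)=\sum_{S\ne\emptyset}(1-t)^{|S|}w(S),\qquad
\cO(t)=\sum_\z\E[I_\z P_tI_\z]=\sum_\z\E(P_\tau I_\z)^2 .
\end{equation}
Both functions are nonincreasing on $[0,1]$. If $\Var_U$ denotes the conditional variance given the weights outside $U$, then
\begin{equation}\label{varU}
\E\Var_U(f)=\sum_{S\cap U\neq\emptyset}\E f_S^2 .
\end{equation}

The first proposition is a version of the covariance formulas in \cite{Cha,ADS}.

\begin{proposition}\label{infl}
For $t\in[0,1]$, $\cO(t)\le-C\,\cC'(t)$.
\end{proposition}

\begin{proof}
Let $F$ be the distribution function of a weight and $\bar F=1-F$. The hazard rate is at most $1$. Hence the density is at most $\bar F$, and $\bar F(s+1)\ge\bar F(s)/e$. If $\phi$ is convex, nondecreasing and Lipschitz, Hoeffding's covariance identity gives
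\begin{align*}
\Var\phi(X_\z)&=\iint\phi'(s)\phi'(s')F(s\wedge s')\bar F(s\vee s')\,ds\,ds'\\
&\ge\frac{F(1)}e\int_1^\infty\phi'(s)^2\bar F(s)\,ds\ \ge\ c\,\E\phi'(X_\z)^2 .
\end{align*}
In the first inequality we kept only $1\le s\le s'\le s+1$. Both inequalities use that $\phi'$ is nondecreasing.

Let $P_\tau^{\z}$ apply the noise to all weights except $X_\z$. By \eqref{CO} and \eqref{varU}, $-\cC'(t)=\sum_\z\E\Var_{\{\z\}}(P^\z_\tau T)$. The function $P_\tau^\z T$ is convex in $X_\z$ with derivative $P^\z_\tau I_\z$. So this sum is at least $c\sum_\z\E(P_\tau^\z I_\z)^2\ge c\,\cO(t)$.
\end{proof}

Next we recall two tail estimates. Let $g(x,\ell)$ be the shape function for displacement $x$ and duration $\ell$. In the CGM, $g(x,\ell)=\ell+\sqrt{\ell^2-x^2}$. We use only that $g$ is homogeneous, even in $x$, and smooth with $\partial_x^2g<0$ on $|x|<\ell$, and that $g_0:=g(0,1)>\E X_\z$.

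For every $\varepsilon>0$, a pair with $|x|\le(1-\varepsilon)\ell$ satisfies
\begin{equation}\label{tail}
\P\big(|G(\p,\q)-g(x,\ell)|\ge y\ell^{1/3}\big)\le Ce^{-cy},\qquad1\le y\le\ell^{1/3};
\end{equation}
see \cite{Joh,LR}. For $\rho\in[\frac14,\frac34]$, let $D_\ell$ be the distance on level $\ell$ between the $\xi[\rho]$-directed geodesic from $\mathbf 0$ and the line $\mathbb R\xi[\rho]$. Then
\begin{equation}\label{trans}
\P(D_\ell\ge y\ell^{2/3})\le Ce^{-cy},\qquad1\le y\le\ell^{1/4};
\end{equation}
see \cite{SS,EJS}.

Fix a small $\varepsilon>0$, and call a pair \emph{central} if $|x|\le(1-\varepsilon)\ell$. Put $c_0=(g_0-\E X_\z)/3$. We call $X$ \emph{regular} if the following hold for all vertices in $[-n,2n]^2$ and all pairs of them with duration $\ell\ge K^3$:
\begin{enumerate}
\item[(i)] $|X_\z|\le K$;
\item[(ii)] $|G(\p,\q)-g(x,\ell)|\le K\ell^{1/3}$ if the pair is central;
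\item[(iii)] $G(\p,\q)\le(g_0-c_0)\ell$ if it is not.
\end{enumerate}
By (i), $G(\p,\q)\ge G(\p,\z)+G(\z,\q)-K$ whenever $\p\le\z\le\q$. We call $(X,\gamma)$ regular if $X$ is regular and
\begin{equation}\label{split}
G(\p,\q)\le G(\p,\z)+G(\z,\q)+2K\qquad\text{for all }\p\le\z\le\q\text{ on }\gamma .
\end{equation}
For a geodesic, \eqref{split} is automatic.

\begin{proposition}\label{reg}
If $\varepsilon$ is small enough, then $(X,\gamma)$ is regular outside an event of negligible probability. When it is regular,
\begin{equation}\label{holder}
|\gamma_s-\gamma_{s'}|\le K^2|s-s'|^{2/3}\qquad\text{for all }s,s'\in[0,n].
\end{equation}
\end{proposition}

\begin{proof}
Conditions (i) and (ii) follow from a union bound and \eqref{tail}. A noncentral pair is joined by at most $e^{\beta\ell}$ paths, where $\beta\to0$ as $\varepsilon\to0$. Each of them has weight above $(\E X_\z+c_0)\ell$ with probability at most $Ce^{-c\ell}$. This gives (iii).

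For \eqref{holder}, bisect $[0,n]$ repeatedly until the intervals are shorter than $K^4$. We claim that the chord of $\gamma$ over each resulting interval of length $\ell$ has slope at most $CK\ell^{-1/3}$ in absolute value. This is true for $[0,n]$.

Consider an interval of length $\ell\ge K^4$ whose slope $m$ obeys this bound, so that $m=o(1)$. Its passage time is $(g_0-o(1))\ell$. By \eqref{split}, (ii) and (iii), both halves are then central. By \eqref{split} and (ii), the values of $g$ on the halves add up to at least $g(m\ell,\ell)-CK\ell^{1/3}$. Since $\partial_x^2g<0$, the slope of each half differs from $m$ by at most $C\sqrt K\ell^{-1/3}$. These errors grow geometrically along successive bisections, and the claim follows.

An arbitrary interval of length $\ell$ is a union of at most two bisection intervals per generation, and of two end pieces shorter than $K^4$. The displacement over it is thus at most $CK\ell^{2/3}+\min(\ell,2K^4)\le K^2\ell^{2/3}$.
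\end{proof}

The next proposition is the rigorous form of the $\sqrt{t\ell}$ in the scaling argument. Let $G^\tau$ denote passage times in the environment $X^\tau$.

\begin{proposition}\label{pert}
For every $\tau\in[0,1]$, outside an event of negligible probability, all pairs in $[-n,2n]^2$ satisfy
\[
|G(\p,\q)-G^\tau(\p,\q)|\le K^2\sqrt{\tau\ell+K},
\]
where $\ell$ is the duration.
\end{proposition}

\begin{proof}
Fix the pair, and let $\Xi$ be the set of resampled vertices between $\p$ and $\q$. The derivatives $J_\z=\partial G(\p,\q)/\partial X_\z$ lie in $[0,1]$ and sum to $\ell+1$. Since $\Xi$ is independent of $X$, Bernstein's inequality gives $\sum_{\z\in\Xi}J_\z\le k:=3(\tau\ell+K)$ outside an event of negligible probability.

Condition on $\Xi$ and on the weights outside $\Xi$. The two passage times are then independent copies of $\phi(\zeta)$, where $\zeta$ is the vector of weights in $\Xi$ and $\phi$ is convex. Let $U$ be the set of $\zeta\in[-K,K]^\Xi$ with $\sum_{\z\in\Xi}J_\z(\zeta)\le k$. For $\zeta,\zeta'\in U$, convexity gives
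\[
\phi(\zeta)-\phi(\zeta')\le2K\sum_{\z\in\Xi}J_\z(\zeta)\one\{\zeta_\z\ne\zeta'_\z\},\qquad\sum_{\z\in\Xi}J_\z(\zeta)^2\le k .
\]
Put $\Delta=2K\sqrt{kK}$. By Theorem \ref{tal}, for every real $a$,
\[
\P(U,\ \phi\le a)\,\P(U,\ \phi\ge a+\Delta)\le e^{-K/4}.
\]
Outside a negligible set of conditionings, $\P(U)\ge3/4$. Take $a$ to be the median of $\phi$, and then the median minus $\Delta$. This shows that $\phi$ is within $\Delta$ of its median, except with probability $8e^{-K/4}+\P(U^c)$. Finally, $2\Delta\le K^2\sqrt{\tau\ell+K}$.
\end{proof}

We now define the event that a location is nearly optimal between two scales. Fix a position $x$, a level $s$ and integers $K^7\le a\le b\le n$. If $b<K^{13}a$, let $\cA(x,s;a,b)$ be the whole probability space. Otherwise it is the event that there exist
\begin{itemize}
\item vertices $\p,\q$ on levels $s-b,\ s+b$, with positions within $K^4b^{2/3}$ of $x$, and
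\item vertices $\p',\q'$ on levels $s-a,\ s+a$, with positions within $K^4a^{2/3}$ of $x$,
\end{itemize}
such that, for all $y$ of the correct parity with $|y-x|\le b^{2/3}$,
\begin{equation}\label{ann}
G(\p,\p')+G(\q',\q)\ge G(\p,\vx y{s-a})+G(\vx y{s+a},\q)-K^4a^{1/3}.
\end{equation}
This event depends only on the levels $s'$ with $a\le|s'-s|\le b$. We call this set of levels an \emph{annulus}.

\begin{proposition}\label{annimp}
Suppose that $(X,\gamma)$ is regular, $b\le\min(s,n-s)$, and $|\gamma_s-x|\le K^3a^{2/3}$. Then $\cA(x,s;a,b)$ occurs, and \eqref{ann} holds even with $K^2$ in place of $K^4$.
\end{proposition}

\begin{proof}
Take $\p,\p',\q',\q$ on $\gamma$. By \eqref{holder} their positions are admissible and the pair $(\p',\q')$ is central. Since $g(\cdot,2a)\le2ag_0$, condition (ii) and \eqref{split} give
\[
G(\p,\q)\le G(\p,\p')+G(\q',\q)+2ag_0+CKa^{1/3}.
\]
Routing through $\vx y{s-a}$ and $\vx y{s+a}$ instead gives
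\[
G(\p,\q)\ge G(\p,\vx y{s-a})+G(\vx y{s+a},\q)+2ag_0-CKa^{1/3}.\qedhere
\]
\end{proof}

The following estimate has the optimal exponent. Independence is what produces the power $2/3$, as the product of two factors with power $1/3$.

\begin{proposition}\label{annprob}
$\P(\cA(x,s;a,b))\le K^{25}(a/b)^{2/3}$.
\end{proposition}

\begin{proof}
We may assume $b\ge K^{13}a$. Put $\delta=C_1K^4b^{-1/3}$, which is $o(1)$ because $b\ge K^{20}$. Let $B^\pm(y)$ be the Busemann function with parameter $\rho=\frac12\mp\delta$ at $\vx y{s+a}$, measured from a fixed vertex of that level. Let $A^\pm(y)$ be the corresponding functions on level $s-a$ for the environment with the order of the levels reversed. The pairs $(A^+,A^-)$ and $(B^+,B^-)$ depend on disjoint half-planes, so they are independent.

Take $C_1$ large. By \eqref{trans}, the following holds outside an event of negligible probability. From every $\vx y{s+a}$ with $|y-x|\le b^{2/3}$, the semi-infinite geodesic of $B^+$ reaches level $s+b$ to the right of $x+K^4b^{2/3}$, and that of $B^-$ reaches it to the left of $x-K^4b^{2/3}$. Then, for $y<y'$ in this window and every admissible $\q$,
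\begin{equation}\label{sand}
B^-(y')-B^-(y)-1\le G(\vx{y'}{s+a},\q)-G(\vx y{s+a},\q)\le B^+(y')-B^+(y)+1 .
\end{equation}
Indeed, the geodesic from $\vx{y'}{s+a}$ to $\q$ meets the $B^+$-geodesic from $\vx y{s+a}$ at some vertex $\z$. The middle term of \eqref{sand} is at most $G(\vx{y'}{s+a},\z)-G(\vx y{s+a},\z)$, which is at most $B^+(y')-B^+(y)$. The lower bound is symmetric. (The terms $\pm1$ are needed only for the polymer.) In the same way, $A^\pm$ bound the increments of $y\mapsto G(\p,\vx y{s-a})$.

Let $[y_L,y_R]$ be the smallest interval with endpoints of the correct parity that contains $[x-K^4a^{2/3},x+K^4a^{2/3}]$. By Bernstein's inequality, outside an event of negligible probability, each of $A^\pm,B^\pm$ oscillates on this interval by at most
\[
C\delta K^4a^{2/3}+CK^3a^{1/3}\le CK^8a^{1/3}.
\]
Put $S^\pm=A^\pm+B^\pm$. In \eqref{ann}, apply the upper bound of \eqref{sand} when $y\le y_L$ and the lower bound when $y\ge y_R$. We obtain, with $l=CK^8a^{1/3}$,
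\[
\max_{x-b^{2/3}\le y\le y_L}\big[S^+(y)-S^+(y_L)\big]<l,
\qquad
\max_{y_R\le y\le x+b^{2/3}}\big[S^-(y)-S^-(y_R)\big]<l .
\]
The first event uses the parameter $\frac12-\delta$ on the left, and the second uses $\frac12+\delta$ on the right. By Theorem \ref{shen} they are independent. Each concerns a random walk with at least $b^{2/3}/4$ steps and drift $O(\delta)$. By Proposition \ref{rw}, each has probability at most $Cl\delta\le CK^{12}(a/b)^{1/3}$. The negligible terms are absorbed because $a/b\ge1/n$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

In this section $\Lambda$ stands for a quantity of the form $\exp(C(\log\log n)^2)$, where $C$ may increase from line to line.

We first show that, on the scales where the noise is weak, the perturbed geodesic is confined to a thin set which can be read from the unperturbed environment.

\begin{proposition}\label{thin}
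Let $r_0\in[1,n/4]$ be an integer, and suppose that $r_0\le K^7$ or $\tau r_0^{1/3}\le\frac14$. There is a set $\cH=\cH(X)\subset\Z^2$ with the following properties.
\begin{enumerate}
\item[(a)] The event $\{\z\in\cH\}$ depends only on the levels at distance less than $r_0$ from that of $\z$, and has probability at most $\Lambda r_0^{-2/3}$.
\item[(b)] Outside an event of negligible probability, $\cH$ contains every vertex of $\gamma^\tau$ whose level is in $[r_0,n-r_0]$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $r_0\le K^7$, take $\cH=\Z^2$. Otherwise define
\[
\ell_0=r_0,\qquad\ell_{j+1}=\max\big(\lceil(\tau\ell_j)^{3/2}\rceil,K^7\big),
\]
and stop at the first $k$ with $\ell_k=K^7$. Put $v_j=2\tau\ell_j^{1/3}$, so that $v_0\le\frac12$. As long as $\ell_{j+1}>K^7$, we have $v_{j+1}\le v_j^{3/2}$ and $\ell_{j+1}\le\ell_jv_j^{3/2}$. Hence the scales decrease strictly and $k\le C\log\log n$.

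Let $\cH$ consist of the vertices $\vx xs$ for which $X\in\cA(x,s;\ell_{j+1},\ell_j-1)$ for all $j<k$. The $k$ annuli are disjoint. By Proposition \ref{annprob},
\[
\P(\z\in\cH)\le\prod_{j<k}K^{25}(2\ell_{j+1}/\ell_j)^{2/3}\le\Lambda r_0^{-2/3}.
\]

For (b), assume that $(X^\tau,\gamma^\tau)$ is regular and that the bound of Proposition \ref{pert} holds. Let $\vx xs\in\gamma^\tau$, $a=\ell_{j+1}$ and $b=\ell_j-1$. By Proposition \ref{annimp}, \eqref{ann} holds in $X^\tau$ with tolerance $K^2a^{1/3}$. The four passage times in \eqref{ann} have duration at most $\ell_j$, and $\tau\ell_j\le a^{2/3}$. Each of them changes by at most $2K^2a^{1/3}$ when $X^\tau$ is replaced by $X$. So \eqref{ann} holds in $X$.
\end{proof}

This already gives the lower bound on the overlap. Let $t\in[0,1]$, and let $r_0$ be the integer part of $\min((4\tau)^{-3},n/4)$, or $1$ if that is zero. Then $r_0\ge c\theta^{-3}$. Let $D$ be the set of vertices with level in $[n/4,3n/4]$ and position in $[-K^2n^{2/3},K^2n^{2/3}]$. By \eqref{holder} and (b),
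\[
\E\sum_{\z\in D\cap\cH}P_\tau I_\z=\E|\gamma^\tau\cap D\cap\cH|\ge n/3 .
\]
By (a), $\E|D\cap\cH|\le\Lambda n^{5/3}r_0^{-2/3}$. The Cauchy--Schwarz inequality and \eqref{CO} yield
\begin{equation}\label{lower}
\cO(t)\ge\frac{(n/3)^2}{\E|D\cap\cH|}\ge\Lambda^{-1}n^{1/3}\theta^{-2},\qquad t\in[0,1].
\end{equation}

We turn to the upper bounds. Fix an integer $r\in[K^7,n]$. Partition the levels $0,\dots,n$ into consecutive intervals, each with between $r$ and $2r$ levels. The vertices on the levels of one interval form a \emph{slab}. Cut each slab into \emph{blocks} by dividing the positions into intervals of length $r^{2/3}$, and ignore the blocks that no path from $\mathbf 0$ to $\mathbf v$ can meet. By \eqref{holder}, a regular $\gamma$ meets at most $CK^2$ blocks of each slab. Let $N(S)$ be the number of slabs that a set $S$ meets.

The next proposition applies to any partial average of $T$.

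\begin{proposition}\label{block}
Let $\Xi$ be a set of vertices, possibly random but independent of $X$. Let $\wt X$ be $X$ with the weights in $\Xi$ resampled, and let $\wt\gamma$ be its geodesic. Put
\[
f=\E[T(\wt X)\mid X],\qquad m_B=\P(\wt\gamma\text{ meets }B\mid X).
\]
Then for every slab $J$,
\[
\E\Var_J(f)\le CK^2r^{2/3}\sum_{B\subset J}\E m_B^2+o_* ,
\]
where the sum is over the blocks of $J$.
\end{proposition}

\begin{proof}
Fix a block $B$, and let $X'$ be $X$ with the weights in $B$ resampled. Build $\wt X'$ from $X'$ with the same set $\Xi$ and the same replacement weights that were used for $\wt X$. Then $\wt X$ and $\wt X'$ are i.i.d.\ fields that agree outside $B$. If $(\wt X,\wt\gamma)$ and $\wt X'$ are regular, then
\begin{equation}\label{onesided}
T(\wt X)-T(\wt X')\le CKr^{1/3}\,\one\{\wt\gamma\text{ meets }B\}.
\end{equation}
To see this, note that if $\wt\gamma$ avoids $B$, it has the same weight in both fields. Otherwise, let $\p,\q$ be its first and last vertices in $J$. This pair is central by \eqref{holder}. Replace the part of $\wt\gamma$ between them by the $\wt X'$-geodesic. By (ii), the loss is at most $2K(2r)^{1/3}$.

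Take conditional expectations in \eqref{onesided} given $(X,X')$. The moments of $T$ are polynomially bounded, so the irregular event contributes a negligible amount, and
\[
\E\Var_B(f)=\E\big(f(X)-f(X')\big)_+^2\le CK^2r^{2/3}\,\E m_B^2+o_* .
\]
By \eqref{varU}, $\E\Var_J(f)\le\sum_{B\subset J}\E\Var_B(f)$.
\end{proof}

Combining the last two propositions, we can bound the number of slabs met by the spectrum in terms of the overlap.

\begin{proposition}\label{many}
Let $r_0=\lfloor(4t_0)^{-3}\rfloor$ and $r=3Kr_0$, and suppose $K^7\le r\le n$. For all $t\le t_0$,
\[
\sum_S(1-t)^{|S|}N(S)\,w(S)\le\Lambda\,t_0\,\cO(t)+o_* .
\]
\end{proposition}

\begin{proof}
By \eqref{varU}, the left side equals $\sum_J\E\Var_J(P_\tau T)$. We apply Proposition \ref{block} with $\wt X=X^\tau$. It suffices to prove
\begin{equation}\label{mass}
\sum_B\E m_B^2\le\Lambda r_0^{-1}\cO(t)+o_* ,
\end{equation}
because $r^{2/3}/r_0\le CKt_0$.

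Let $\cH$ be given by Proposition \ref{thin}, which applies since $\tau\le t_0$. Fix a block $B$ of a slab $J$. Let $B^+$ be the set of vertices of $J$ whose position is within $K^2(2r)^{2/3}$ of that of some vertex of $B$. If $\gamma^\tau$ is regular and meets $B$, then it crosses $J$ inside $B^+$.

Choose $K$ disjoint intervals of $3r_0$ levels in $J$. Let $U_1,\dots,U_K$ be the parts of $B^+$ on their middle thirds. By Proposition \ref{thin}(a), the variables $|U_i\cap\cH|$ are independent and have mean at most $\Lambda r_0$. By Markov's inequality, outside an event of probability $2^{-K}$, there is an index $i=i(X)$ with $|U_i\cap\cH|\le2\Lambda r_0$.

Let $e=e(X)$ be the conditional probability, given $X$, that $(X^\tau,\gamma^\tau)$ is irregular or that the inclusion in Proposition \ref{thin}(b) fails. Then $\E e=o_*$. For the index $i$ above,
\[
r_0(m_B-e)\le\sum_{\z\in U_i\cap\cH}P_\tau I_\z\le(2\Lambda r_0)^{1/2}\Big(\sum_{\z\in B^+}(P_\tau I_\z)^2\Big)^{1/2}.
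\]
Hence $\E m_B^2\le4\Lambda r_0^{-1}\sum_{\z\in B^+}\E(P_\tau I_\z)^2+o_*$. Each vertex lies in at most $CK^2$ of the sets $B^+$. Summing over $B$ and using \eqref{CO} proves \eqref{mass}.
\end{proof}

It remains to bound the part of the spectrum that meets few slabs. No noise is involved in this step.

\begin{proposition}\label{few}
For $K^7\le r\le n$ and $2\le M\le n$,
\[
\sum_{1\le N(S)\le M}w(S)\le(KM)^{C\log M}\,n^{1/3}r^{1/3}.
\]
\end{proposition}

\begin{proof}
Number the slabs consecutively. Let $\Sigma_0$ be the set of slabs met by $S$, where $1\le|\Sigma_0|\le M$. If $\Sigma_i$ has more than one element, cut it at its largest gap, of size $d_i$, and let $\Sigma_{i+1}$ be a part with at most half of its elements. After $m\le\log_2M$ cuts, a single slab $J$ remains. Every other $J'\in\Sigma_0$ was separated from $J$ by some cut $i$, and then $d_i\le|J'-J|\le Md_i$.

Round each $d_i$ down to a power of two, $\hat d_i$. Then $S$ meets $J$, and avoids the union $W$ of all slabs $J'\ne J$ with
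\[
|J'-J|\notin\bigcup_{i<m}[\hat d_i,2M\hat d_i].
\]
For each $J$ there are at most $K^{C\log M}$ such sets $W$.

Fix $J$ and $W$. By \eqref{varU}, the total weight of the sets $S$ that meet $J$ and avoid $W$ is $\E\Var_J(f)$, where $f$ is the average of $T$ over the weights in $W$. We apply Proposition \ref{block} with $\Xi=W$, and must bound $m_B$.

Choose a level $s$ of $J$, and put $h_J=\min(s,n-s)$. A level $s'\in[0,n]$ belongs to $W$ unless $|s'-s|$ lies in
\[
[0,4r]\cup\bigcup_{i<m}\big[\tfrac12\hat d_ir,\ 8M\hat d_ir\big].
\]
Remove this set from the integers in $[0,h_J]$. What remains is a union of at most $m+1$ disjoint intervals $[a_j,b_j]$ with $a_j>4r$. Each removed interval in the union over $i$ has endpoint ratio $16M$, so
\[
\prod_j\frac{a_j}{b_j}\le(CM)^{m+1}\frac r{h_J\vee r}.
\]

Let $B$ be a block of $J$, and let $x$ be the position of one of its vertices. Suppose $(\wt X,\wt\gamma)$ is regular and $\wt\gamma$ meets $B$. By \eqref{holder} and Proposition \ref{annimp}, $\wt X\in\cA(x,s;a_j,b_j)$ for every $j$. These events depend on disjoint sets of levels inside $W$. They are therefore independent of each other and of $X$. Let $e$ be the conditional probability, given $X$, that $(\wt X,\wt\gamma)$ is irregular. Proposition \ref{annprob} gives
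\[
m_B\le(KM)^{C\log M}\Big(\frac r{h_J\vee r}\Big)^{2/3}+e .
\]
Also $\sum_{B\subset J}m_B\le CK^2+Cne$, and $\E e=o_*$. By Proposition \ref{block},
\[
\E\Var_J(f)\le(KM)^{C\log M}\,r^{2/3}\Big(\frac r{h_J\vee r}\Big)^{2/3}.
\]
Now sum over $W$ and $J$, using $\sum_J(r/(h_J\vee r))^{2/3}\le C(n/r)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove the upper bound on $\cC(t_0)$. By regularity, $\cC(0)\le CK^2n^{2/3}$. This gives the bound when $t_0\le Kn^{-1/3}$. By monotonicity, the case $t_0>K^{-3}$ follows from the case $t_0=K^{-3}$. Both reductions lose only a power of $K$.

So let $Kn^{-1/3}\le t_0\le K^{-3}$, and choose $r$ as in Proposition \ref{many}. Then $K^7\le r\le n$. For $M\ge2$, put $w_M=\sum_{1\le N(S)\le M}w(S)$. By Propositions \ref{many} and \ref{infl}, for all $t\le t_0$,
\[
M\big(\cC(t)-w_M\big)\le\sum_S(1-t)^{|S|}N(S)w(S)\le-\Lambda t_0\,\cC'(t)+\eta_n ,
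\]
where $\eta_n\ge0$ is negligible and does not depend on $t$. Take $M=K\Lambda$, with the $\Lambda$ of this display. Then
\[
t\mapsto e^{Kt/t_0}\big(\cC(t)-w_M-\eta_n\big)
\]
is nonincreasing on $[0,t_0]$. Consequently
\[
\cC(t_0)\le w_M+\eta_n+e^{-K}\cC(0).
\]
We have $\log M\le C(\log\log n)^2$ and $r^{1/3}\le K/t_0$. Proposition \ref{few} thus gives
\[
\cC(t_0)\le\exp\big(C(\log\log n)^4\big)\,n^{1/3}/t_0 .
\]

The other three bounds now follow. The lower bound on $\cO$ is \eqref{lower}. By Proposition \ref{infl} and monotonicity,
\[
\tfrac t2\,\cO(t)\le\int_{t/2}^t\cO(u)\,du\le C\,\cC(t/2).
\]
This is the upper bound on $\cO$ for $t\ge n^{-1/3}$. For smaller $t$, use $\cO(t)\le n+1$. Finally, since $\cC(1)=0$ and $2\theta\le1$,
\[
\cC(t)\ge c\int_\theta^{2\theta}\cO(u)\,du\ge c\,\theta\,\cO(2\theta),
\]
and \eqref{lower} gives the lower bound on $\cC$.
\end{proof}

\section{Modifications for the inverse-gamma polymer}\label{poly}

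Now $\gamma$ is a sample from $Q=Q_{\mathbf 0,\mathbf v}$, and all probabilities include this sampling. The variable $I_\z=Q(\z\in\gamma)$ is again the derivative of the convex function $T$, and \eqref{CO} still holds. The weight $X_\z$ has the Gumbel law, whose hazard rate is at most $1$. The derivatives $J_\z=Q_{\p,\q}(\z\in\pi)$ lie in $[0,1]$ and sum to $\ell+1$. So the proofs of Propositions \ref{infl} and \ref{pert} apply as written.

The shape function is explicit \cite{Sep12} and has the listed smoothness and concavity. Jensen's inequality gives $g_0\ge\E X_\z+\log2$. The estimate \eqref{tail} is proved in \cite{BSS}. The estimate \eqref{trans}, for the annealed law of the semi-infinite polymer with direction $\xi[\rho]$, is the exit point bound for the stationary model; see \cite{RSS}. Maximality of the geodesic was used in only three places, which we now revisit.

\medskip\noindent\emph{Regularity.}
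For (iii), bound $Z(\p,\q)$ by the number of paths times its largest term, and take $\beta<c_0$. For \eqref{split}, note that there are polynomially many triples of vertices. Outside an event of negligible probability, every triple $\p\le\z\le\q$ on the sampled path therefore satisfies $Q(\p,\z,\q\in\gamma)\ge e^{-K}$. Then
\[
\frac{Z(\p,\z)Z(\z,\q)e^{-X_\z}}{Z(\p,\q)}=Q(\z\in\gamma\mid\p,\q\in\gamma)\ge e^{-K},
\]
which together with (i) gives \eqref{split}.

\medskip\noindent\emph{The comparison \eqref{sand}.}
Write $\mathbf y=\vx y{s+a}$ and $\mathbf y'=\vx{y'}{s+a}$, with $y<y'$. Let $\pi^+_y(\z)$ be the quenched probability that the semi-infinite polymer of $B^+$ from $\mathbf y$ passes through the vertex $\z$ of level $s+b$. Decomposing the partition functions at that level gives
\[
e^{B^+(y')-B^+(y)}\ge\sum_{\z}\pi_y^+(\z)\frac{Z(\mathbf y',\z)}{Z(\mathbf y,\z)},
\]
where the sum is over the vertices that can be reached from $\mathbf y$. By planarity, the ratio is nondecreasing in the position of $\z$. By \eqref{trans} and Markov's inequality, outside an event of negligible probability, $\pi^+_y$ gives mass at least $1/2$ to the right of $x+K^4b^{2/3}$ for every $y$ in the window. This proves the upper bound in \eqref{sand}, with $\log2$ in place of $1$. The lower bound is symmetric.

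\medskip\noindent\emph{The inequality \eqref{onesided}.}
Let $Q,G$ refer to $\wt X$ and let $G'$ refer to $\wt X'$, both environments being regular. Let $\p,\q$ be the first and last vertices of $\wt\gamma$ in the slab. The ratio of the two partition functions is $E^Q[e^{G'(\p,\q)-G(\p,\q)}]$. By Jensen's inequality,
\[
T(\wt X)-T(\wt X')\le E^Q\big[G(\p,\q)-G'(\p,\q)\big].
\]
Fix a central pair, and let $\alpha$ be the $Q_{\p,\q}$-probability of meeting $B$. Paths that avoid $B$ have the same weight in both fields, so $G-G'\le-\log(1-\alpha)$. By (ii), also $G-G'\le2K(2r)^{1/3}$. Using the first bound when $\alpha\le\frac12$ and the second otherwise, we get $G-G'\le CKr^{1/3}\alpha$. For a noncentral pair, (i) gives $G-G'\le CKn$. Therefore
\[
T(\wt X)-T(\wt X')\le CKr^{1/3}Q(\wt\gamma\text{ meets }B)+CKn\,Q\big((\wt X,\wt\gamma)\text{ is irregular}\big).
\]
The last term has negligible second moment, so Proposition \ref{block} follows as before.

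\medskip
The remaining arguments of Sections \ref{prelim} and \ref{proof} use the path only through \eqref{split}, \eqref{holder} and the identity $P_\tau I_\z=\P(\z\in\gamma^\tau\mid X)$. This completes the proof of Theorem \ref{main} for the polymer.

\subsection{Proofs of Theorems \ref{spec} and \ref{indep}}

These proofs apply to both models.

\begin{proof}[Proof of Theorem \ref{spec}]
Let $W_k=\sum_{1\le|S|\le k}w(S)$. Since $(1-\frac1{2k})^k\ge\frac12$, we have $W_k\le2\,\cC(\frac1{2k})$, which gives the upper bound.

If $k\ge2K$, take $t=K/k\in[n^{-1/3},\frac12]$. Then $\cC(t)\le W_k+e^{-K}\cC(0)$, and Theorem \ref{main} gives the lower bound. If $k<2K$, Proposition \ref{infl} gives $W_k\ge W_1=-\cC'(1)\ge c\,\cO(1)$, and we use \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Apply Theorem \ref{main} to each pair, using monotonicity if $t>\frac12$. This gives $\Cov(Y_i,Y_i^t)\to0$. Since $P_t$ is positive semidefinite, $\Cov(Y_i,Y_j^t)\to0$ for all $i,j$.

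Condition on the set $\Xi$ of resampled vertices. The entries of $Y$ and $Y^t$ are then increasing functions of independent variables, and the separate laws of $Y$ and $Y^t$ do not depend on $\Xi$. Apply Proposition \ref{newman} conditionally and average over $\Xi$. We obtain
\[
|\Cov(\phi(Y),\psi(Y^t))|\le C\sum_{i,j}\Cov(Y_i,Y^t_j)\longrightarrow0 .\qedhere
\]
\end{proof}

\appendix
\section{Appendix: Standard inequalities}

\subsection{Random walk estimate}

\begin{proposition}[{\cite[Proposition A.13]{RSS}; also \cite[Appendix A.2]{Shen}}]\label{rw}
Let $S_k$ be a random walk whose i.i.d.\ steps have mean $\mu$, variance $1$ and third absolute central moment $c_3$. There is an absolute constant $C$ such that, for all $l>0$ and $N\ge1$,
\[
\P\Big(\max_{1\le k\le N}S_k<l\Big)\le C(c_3l+c_3^2)\big(|\mu|+N^{-1/2}\big).
\]
\end{proposition}

\subsection{Inequalities for product measures}

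\begin{theorem}[{\cite[Theorem 4.1.1]{Tal}}]\label{tal}
Let $\P$ be a product measure on a finite product of spaces. For a measurable set $A$, put
\[
d(\zeta,A)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \inf_{\zeta'\in A}\ \sum_i\alpha_i\one\{\zeta_i\ne\zeta'_i\}.
\]
Then $\P(A)\,\P(d(\cdot,A)\ge y)\le e^{-y^2/4}$ for all $y\ge0$.
\end{theorem}

\begin{proposition}[{\cite{New}}]\label{newman}
Let the entries of the vectors $Y,Y'$ be square-integrable increasing functions of independent real random variables. If $\phi,\psi$ are $1$-Lipschitz for the $\ell^1$ norm, then
\[
|\Cov(\phi(Y),\psi(Y'))|\le\sum_{i,j}\Cov(Y_i,Y'_j).
\]
\end{proposition}

This is Harris's inequality applied to the increasing functions $\sum_iY_i\pm\phi(Y)$ and $\sum_jY'_j\pm\psi(Y')$.

\end{document}
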